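# Free boundary minimal surfaces of genus zero with arbitrary finite symmetry group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite subgroup $G$ of $\mathrm O(3)$ is the full symmetry group of an embedded free boundary minimal surface of genus zero in the unit ball. The number $b$ of boundary components can be any sufficiently large multiple of $|G|$, and the number of examples tends to infinity with $b$. In particular, examples with trivial symmetry group exist for all large $b$. The only asymmetric example in the literature was obtained with computer assistance. Our proof uses none. It places an explicit unstable cluster of necks inside a configuration whose other necks are positioned by minimisation.

## 1 Introduction

A compact surface $\Sigma$ in the unit ball $\mathbb B^3$ is a *free boundary minimal surface* if its mean curvature vanishes and it meets $\mathbb S^2$ at a right angle along $\partial\Sigma$. Its *symmetry group* is $\{R\in\mathrm O(3): R\Sigma=\Sigma\}$. Many embedded examples have been found since the work of Fraser and Schoen [FS1, FS2], and most owe their existence to a symmetry. We recall what three approaches say about this group.

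*Equivariant constructions* fix a nontrivial finite group in advance. Gluing [FPZ, KZ] uses it to control the linearised problem, min-max theory [FrS] to control the topology, and eigenvalue optimisation [KKMS] to restrict the class of metrics. The resulting surface is invariant under the chosen group, but it may have further symmetries.

*Unconstrained maximisation* of the first Steklov eigenvalue gives an embedded surface of genus zero for every number $b$ of boundary components [FS2, KKMS]. These surfaces approach $\mathbb S^2$ as $b\to\infty$ [GL, KS]. Their symmetry groups are unknown for large $b$.

*Rigorous numerics* allowed Platt, Schulz and Wood [PSW] to prove that an example with trivial symmetry group exists. It has genus zero and $61$ boundary components. With this method, each further example needs its own computation.

This leaves two questions: whether there are infinitely many asymmetric examples, and which groups occur. We answer both in genus zero.

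**Theorem 1.1.** *Let $G\subset \mathrm O(3)$ be a finite group. For every sufficiently large multiple $b$ of $|G|$, there is an embedded free boundary minimal surface $\Sigma\subset\mathbb B^3$ such that:*

1. *$\Sigma$ has genus zero and $b$ boundary components.*
2. *The symmetry group of $\Sigma$ equals $G$.*
3. *$\Sigma$ lies within distance $3b^{-1}\log b$ of $\mathbb S^2$.*

*The number of pairwise non-congruent such surfaces tends to infinity with $b$.*

**Corollary 1.2.** *For every sufficiently large $b$, the ball contains an embedded free boundary minimal surface of genus zero with $b$ boundary components and trivial symmetry group. The symmetry groups of embedded examples of genus zero with at least three boundary components are exactly the finite subgroups of $\mathrm O(3)$.*

These groups are finite because a surface of negative Euler characteristic has no nonzero Killing field tangent to its boundary.

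**Remark 1.3.** The proof uses compactness and gives no explicit threshold for $b$. It does not determine the symmetries of the Steklov maximisers.

Our surfaces consist of a sheet close to $\mathbb S^2$, joined to it by $b$ small necks. As in [PSW], we parametrise them by circle domains. Section 2 reduces the problem to finding a critical point of a function of the centres and radii, and Section 3 shows that the necks interact like logarithmic charges.

The minimisers of such an energy are not explicit, and neither their symmetries nor their nondegeneracy are known. We therefore prescribe only a bounded number of necks. These form a *core*, which carries the desired symmetry, inside a *cage* of two concentric rings (Section 4). All other necks are placed by minimisation (Section 5). We show that they stay out of the cage and exert only a small field on it. A single ring is almost degenerate with respect to elliptical deformations, which is why we use two. Section 6 reads off the symmetry group from the core.

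Several ideas come from earlier work. The relation between necks and Coulomb energies is due to Chu and Stern [CS], who build on the doubling theory of Kapouleas and McGrath [KM]. They minimise such an energy and obtain nondegeneracy by perturbing the ambient metric, which is not possible here. For genus zero surfaces in the ball, the logarithmic energy was derived formally by Chen and Osting [CO]. Our balancing constraint is that of Hersch [He]. Moving one charge to a better position is a standard argument for Coulomb minimisers, going back to Lieb (see [LRY]). The Fourier analysis of a vortex ring is due to Havelock [Ha]. Asymmetric vortex equilibria were found numerically by Aref and Vainchtein [AV], by adding vortices at points of relative rest, and rigorously in the presence of a dominant vortex in [BH]. The final existence step is Ważewski's principle [Co].

## 2 The constrained energy of a circle domain

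**Circle domains.** Throughout, $\varepsilon=2/\sqrt b$ and $L=\log(1/\varepsilon)$. A *configuration* $c$ consists of centres $p_j\in\mathbb S^2$ and radii $r_j$. Let $z_j$ be the stereographic coordinate at $p_j$ in which the metric is $(1+|z_j|^2/4)^{-2}|dz_j|^2$. Put $D_j=\{|z_j|<r_j\}$ and $\Omega=\mathbb S^2\setminus\bigcup D_j$. On $\partial D_j$ we write $z_j=r_j\mathbf e$ with $|\mathbf e|=1$. The unit normal pointing into $\Omega$ is $\nu$, and the unit tangent is $\tau$.

**Definition 2.1.** Let $0<\delta<1$. A configuration, with any number of discs, is *admissible* if

- $r_j=\varepsilon^2a_j$ with $\delta\le a_j\le1/\delta$,
- $|p_j-p_l|\ge\delta\varepsilon$ for $j\ne l$, and
- every disc of radius $L^2\varepsilon$ contains a centre.

In Sections 2 and 3, $\delta$ is fixed, $b\to\infty$, and all estimates are uniform over admissible configurations. We write $A\lesssim B$ or $A=O^*(B)$ if $|A|\le L^CB$ for an absolute constant $C$ and large $b$.

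Let $\|\cdot\|$ be the norm of $H^1(\Omega)$. Harmonic extension into the discs is uniformly bounded from $H^1(\Omega)$ to $H^1(\mathbb S^2)$, so the Sobolev inequalities hold uniformly. Weak limits refer to these extensions. Comparing means on concentric circles gives $\int_{\partial\Omega}V^2\lesssim\|V\|^2$.

**The torsion function.** Let $-\Delta u=2$ in $\Omega$ and $u=0$ elsewhere, and put $\rho_0=\partial_\nu u\geq 0$. Define the *charge* $q_j$ by $\int_{\partial D_j}\rho_0=2\pi\varepsilon^2q_j$. Define $\kappa_j\in\mathbb R^2$ by writing the first Fourier mode of $u$ on the circle $|z_j|=s\le\delta\varepsilon/2$ as $\varepsilon(s-r_j^2/s)\,\kappa_j\cdot\mathbf e$. Let $d$ be the minimum of $\varepsilon$ and the distance to the nearest centre.

**Lemma 2.2.** *We have $u\lesssim\varepsilon^2$, $|du|\lesssim\varepsilon^2/d$ and $q_j,\kappa_j\lesssim1$. Moreover,*
$$\rho_0=\varepsilon^2q_j/r_j+2\varepsilon\,\kappa_j\cdot\mathbf e+O^*(\varepsilon^2)\quad\text{on }\partial D_j,\tag{2.1}$$
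$$\int_{\partial\Omega}\rho_0VV'-2\int_\Omega VV'\lesssim\varepsilon^{1/2}\|V\|\|V'\|.\tag{2.2}$$

*Proof.* The maximum $M$ of $u$ is attained in some disc $|z_j|\le s=2L^2\varepsilon$. The function $u+|z_j|^2$ is subharmonic on $r_j<|z_j|<2s$, so
$$M\le r_j^2+(M+4s^2)\frac{\log(s/r_j)}{\log(2s/r_j)}.$$
Thus $M\lesssim\varepsilon^2$. Elliptic estimates at scale $d$ bound $du$. Separation of variables on $r_j<|z_j|<\delta\varepsilon/2$ bounds $q_j,\kappa_j$ and gives (2.1). The left side of (2.2) equals $-\int\langle du,d(VV')\rangle$, and $\int|du|^4\le2\sup|du|^2\int u\lesssim\varepsilon^2$. ∎

**The constrained energy.** Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put $\chi=\prod_j\chi_0(|z_j|/r_j)$.

**Definition 2.3.** Let
$$\mathcal E(c)=\min\Big\{\tfrac12\int_\Omega|d\Phi|^2:\ \Phi\in H^1(\Omega,\mathbb R^3),\ |\Phi|=1\text{ on }\partial\Omega,\ \int_\Omega\chi\Phi=0\Big\},\qquad f=\frac{4\pi-\mathcal E}{2\pi\varepsilon^4}.$$

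The minimum exists by the direct method. Let $X:\mathbb S^2\to\mathbb R^3$ be the inclusion. We normalise a minimiser so that it maximises $\int_\Omega\Phi\cdot X$ in its orbit under $\mathrm O(3)$.

**Proposition 2.4.** *The following hold for large $b$.*

1. *The function $f$ is $\mathrm O(3)$-invariant and of class $C^1$ near every admissible configuration.*
2. *$\varepsilon\nabla_{p_j}f=-q_j\kappa_j+O^*(\varepsilon)$.*
3. *If $c,c'$ are admissible and $c'$ arises from $c$ by adding boundedly many discs, then*
$$f(c')-f(c)=\sum_{\text{new }j}\Big(a_j^2-\tfrac12q_j'\,\varepsilon^{-2}u(p_j)\Big)+O^*(\varepsilon).$$
*Here $u$ belongs to $c$ and $q_j'$ to $c'$.*
4. *If $c$ is a critical point of $f$, the normalised minimiser $\Phi$ is a free boundary minimal embedding with $|\Phi-X|\lesssim\varepsilon^2$. It is equivariant under the symmetries of $c$.*

We use three known results.

- **Regularity** [Sch, JLZ, LP]. A weakly harmonic map from a half-disc with $|\Phi|\le 2$ and free boundary on $\mathbb S^2$ is smooth up to the free boundary. If its energy is below a universal constant, then $|d\Phi|\le C\|d\Phi\|_{L^2}$ on the half-disc of half the radius.
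- **Conformality** [PSW, Propositions 2.2 and 2.9]. Let $\Phi$ be a nonconstant free boundary harmonic map on a circle domain. If $|\partial_\nu\Phi|^2-|\partial_\tau\Phi|^2$ is orthogonal to $1$ and $\mathbf e$ on each boundary circle, then $\Phi$ is conformal and has no branch points on the boundary.
- **Embeddedness** [PSW, Lemma 6.4], based on [FS2, Proposition 8.1]. Such a map is an embedding if there are at least two boundary circles and the form $\int_\Omega|dV|^2-\int_{\partial\Omega}|\partial_\nu\Phi|V^2$ has index one.

**An approximate minimiser.** Let $\iota_j:\mathbb C\to T_{p_j}\mathbb S^2$ be the isometry given by $z_j$. Let $\varphi_j$ be a radial cutoff equal to $1$ for $|z_j|\le\delta\varepsilon/8$ and to $0$ for $|z_j|\ge\delta\varepsilon/4$. Put
$$\Phi_0=(1-u)X+w,\qquad w=\sum_j\varphi_j\,\iota_j(r_j^2/\bar z_j),$$
$$Q_0(V,V')=\int_\Omega dV\cdot dV'-\int_{\partial\Omega}\rho_0\,V\cdot V'.$$

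**Lemma 2.5.** *We have $Q_0(\Phi_0,V)\lesssim\varepsilon^2\|V\|$ for all $V$. Every normalised minimiser satisfies $\|\Phi-\Phi_0\|\lesssim\varepsilon^2$.*

*Proof.* Test $-\Delta u=2$ with $X\cdot V$ and $-\Delta X=2X$ with $V$. This gives
$$Q_0((1-u)X,V)=-\int_{\partial\Omega}\partial_\nu X\cdot V-\int u\,dX\cdot dV+\int\langle du,dX\rangle\cdot V .$$
The last two terms are $O^*(\varepsilon^2)\|V\|$, after one integration by parts. On $\partial\Omega$, both $w$ and $\partial_\nu w+\partial_\nu X$ are $O^*(\varepsilon^2)$. Finally, $\Delta w\lesssim\varepsilon$ is supported in the cutoff annuli and has mean zero on each. By the Poincaré inequality, each annulus contributes $O^*(\varepsilon^3)$ times the $L^2$ norm of $dV$ on it. There are $O(\varepsilon^{-2})$ annuli, so the first claim follows.

On $\partial D_j$, the norm $|\Phi_0|$ is constant and equal to $1+O(r_j^2)$. Also $\int\chi\Phi_0\lesssim\varepsilon^2$. Multiply $\Phi_0$ by suitable factors $1+O(r_j^2)\varphi_j$. Then compose with the time-one flow of $y\mapsto|y|^2e-(e\cdot y)y$, for a suitable vector $e\lesssim\varepsilon^2$. This yields a competitor $\Phi_1$ with $\|\Phi_1-\Phi_0\|\lesssim\varepsilon^2$. In particular, $\mathcal E\le4\pi+o(1)$.

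Put $V=\Phi-\Phi_1$. Both maps have unit length on $\partial\Omega$, so minimality gives $Q_0(\Phi,\Phi)\le Q_0(\Phi_1,\Phi_1)$. Hence
$$Q_0(V,V)\le O^*(\varepsilon^2)\|V\|.\tag{2.3}$$
Any weak limit of $\Phi$ as $b\to\infty$ has mean zero, energy at most $4\pi$, and unit length by (2.2). Its components are therefore first eigenfunctions of $\mathbb S^2$. So the limit is an isometry, and by the normalisation it is $X$. Thus $V\to0$ in $L^2$, and $\|V\|\to0$ by (2.2) and (2.3).

Suppose the second claim fails. Along a sequence, $\hat V=V/\|V\|$ then satisfies $\limsup Q_0(\hat V,\hat V)\le0$. Its weak limit $V_\infty$ has mean zero and $\int|dV_\infty|^2\le2\int|V_\infty|^2$, so it is linear. On $\partial\Omega$ we have $2\Phi_1\cdot\hat V=-\|V\||\hat V|^2$, so (2.2) gives $V_\infty\cdot X=0$. Thus $V_\infty=e\times X$ for some $e$. The normalisation gives $\int V\cdot(e\times X)\lesssim\varepsilon^2$, so $V_\infty=0$. Now (2.2) implies $\|\hat V\|\to0$, a contradiction. ∎

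**Lemma 2.6.** *A normalised minimiser is smooth and solves $-\Delta\Phi=\chi\lambda$ and $\partial_\nu\Phi=-\rho\Phi$, for some $\lambda\in\mathbb R^3$ and some function $\rho$ on $\partial\Omega$. Moreover:*

- *(a) $\lambda\lesssim\varepsilon^2$, $d\Phi\lesssim1$ and $\Phi-X\lesssim\varepsilon^2$.*
- *(b) $\tilde u:=\frac12(1-|\Phi|^2)=u+O^*(\varepsilon^3)$, $\rho=\rho_0+O^*(\varepsilon)$ and $\int_{\partial D_j}(\rho-\rho_0)\mathbf e\lesssim\varepsilon^4$.*
- *(c) On $\partial D_j$, $\partial_\tau\Phi=A_j\tau+O^*(\varepsilon^2)$ in quadratic mean, for a linear map $A_j=2\iota_j+O^*(\varepsilon)$.*

*Proof.* (a) The vector $\lambda$ is the Lagrange multiplier of the constraint. Test the weak equation with $V=e-(e\cdot\hat\Phi)\hat\Phi$, where $\hat\Phi=\Phi/\max(1,|\Phi|)$. We get $\lambda\cdot\int\chi V=Q_0(\Phi,V)\lesssim\varepsilon^2|e|$, while $\int\chi V=\frac{8\pi}3e+o(|e|)$. Hence $\lambda\lesssim\varepsilon^2$, and $|\Phi|\le1+|\lambda|u\le2$.

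On the collar $r_j<|z_j|<2r_j$, the map is harmonic with energy $O^*(\varepsilon^4)$. The regularity theorem gives smoothness and $d\Phi\lesssim1$ near $\partial\Omega$. Elsewhere this bound follows from Lemma 2.5 and interior estimates at scale $d$. The mean of $\Phi-\Phi_0$ on any disc of radius $\varepsilon^2$ is at most $C\sqrt L\,\|\Phi-\Phi_0\|$. With the gradient bound, this gives $\Phi-X\lesssim\varepsilon^2$.

(b) The function $v=\tilde u-u$ vanishes on $\partial\Omega$ and satisfies
$$\partial_\nu v=\rho-\rho_0,\qquad -\Delta v=S:=|d\Phi|^2-2-\chi\lambda\cdot\Phi\lesssim1.$$
Since $|d\Phi_0|^2-2\lesssim\varepsilon^4/d^2$, Lemma 2.5 shows that $S$ has $L^2$ norm $O^*(\varepsilon^2)$ on every disc of radius $\varepsilon$.

Let $v_1$ be the convolution of $|S|$ with the kernel $\frac1{2\pi}\log(\varepsilon/\mathrm{dist})$, smoothly cut off within distance $\varepsilon$. Then $0\le v_1\lesssim\varepsilon^3$ and $-\Delta v_1\ge|S|-O^*(\varepsilon)$. The maximum principle gives $|v|\le v_1+O^*(\varepsilon)u\lesssim\varepsilon^3$. Boundary estimates at scale $r_j$ give $\partial_\nu v\lesssim\varepsilon$. The last claim is Green's formula for $v$ and $\varphi_jr_j/\bar z_j$.

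(c) Let $P$ be the projection onto $T_{p_j}\mathbb S^2$, and put $F=P\Phi-\iota_j(z_j+r_j^2/\bar z_j)$ on $r_j\le|z_j|\le R=\delta\varepsilon/2$. By (a), $F$, $\Delta F$ and $\partial_\nu F$ are all $O^*(\varepsilon^2)$. After subtracting a Newton potential with gradient $O^*(\varepsilon^3)$, we may assume that $F$ is harmonic.

The coefficient $\alpha_k$ of $|z_j|^k$ in the $k$-th Fourier mode of $F$ is then $O^*(\varepsilon^2)R^{-k}$. Up to a phase, the $k$-th mode of $\partial_\tau F$ is $2k\alpha_kr_j^{k-1}$ minus the $k$-th mode of $\partial_\nu F$. So $\partial_\tau F$ is a first mode of size $O^*(\varepsilon)$ plus $O^*(\varepsilon^2)$. Finally, $p_j\cdot\partial_\tau\Phi\lesssim\varepsilon^2$ because $\partial_\tau\Phi\perp\Phi$. ∎

*Proof of Proposition 2.4.* (1) Define $Q$ like $Q_0$, with $\rho$ in place of $\rho_0$. By Lemma 2.6(b), $Q-Q_0\to0$ in norm. The eigenvalue of $\mathbb S^2$ following $2$ is $6$. So the compactness argument of Lemma 2.5 shows that $Q$ is positive definite on scalar functions with $\int\chi V=0$ and $\int\chi V\Phi=0$. Also $Q(\Phi,V)=\lambda\int\chi V$ for scalar $V$. Therefore
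$$Q\ge0\ \text{ on }\Big\{\int\chi V=0\Big\},\text{ with kernel spanned by the components of }\Phi.\tag{2.4}$$
Any other minimiser $\Phi'$ satisfies $Q(\Phi',\Phi')=Q(\Phi,\Phi)=0$, so $\Phi'=A\Phi$ for a matrix $A$. The set $\Phi(\partial\Omega)$ is $o(1)$-dense in $\mathbb S^2$, and $|A\Phi|=1$ there. Hence $A\in\mathrm O(3)$, and the normalised minimiser is unique.

Pull back nearby domains to $\Omega$, and restore the constraint by adding a constant vector times a fixed interior bump function. Then $\mathcal E$ is the minimum, over a fixed set of maps, of a functional depending smoothly on $c$. The normalised minimisers are unique and vary continuously in $H^1$, so $\mathcal E$ is $C^1$.

Let a vector field $\mathsf Z$ induce a variation of $c$, and let $\mathsf q=\Phi^*g_{\mathbb R^3}-\frac12|d\Phi|^2g_{\mathbb S^2}$. Differentiating the Lagrangian and integrating by parts gives
$$\begin{aligned}\dot{\mathcal E}&=-\tfrac12\int\langle\mathsf q,\mathcal L_{\mathsf Z}g_{\mathbb S^2}\rangle-\lambda\cdot\int\Phi\,\big(\dot\chi+\operatorname{div}(\chi\mathsf Z)\big)\\&=\tfrac12\int_{\partial\Omega}(\mathsf Z\cdot\nu)\big(\rho^2-|\partial_\tau\Phi|^2\big)-\lambda\cdot\int\dot\chi\,\Phi.\end{aligned}\tag{2.5}$$

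(2) Move $p_j$ with unit velocity $\dot p$, so that $\mathsf Z\cdot\nu=\dot p\cdot\mathbf e$. The last term of (2.5) is $O^*(\varepsilon^4)$. Since $|A_j\tau|^2$ is even in $\mathbf e$, Lemma 2.6(c) shows that the term containing $\partial_\tau\Phi$ is $O^*(\varepsilon^4)$ too. By (2.1) and Lemma 2.6(b), the remaining term is $2\pi\varepsilon^3q_j\,\kappa_j\cdot\dot p+O^*(\varepsilon^4)$.

(3) We have $2\mathcal E(c)=\int_{\partial\Omega}\rho$. Apply Green's formula on $\Omega'$ to the two minimisers $\Phi,\Phi'$. By the constraints, the interior terms are $O^*(\varepsilon^6)$. On $\partial\Omega'$ we have $\Phi\cdot\Phi'=1-\tilde u-\frac12|\Phi-\Phi'|^2$, and $|\Phi-\Phi'|^2\lesssim\varepsilon^4$.

On the old circles $\rho_0\ge\rho_0'$, with total difference $O^*(\varepsilon^2)$. So $\int_{\partial\Omega}|\rho-\rho'|\lesssim\varepsilon$. It follows that
$$2\mathcal E(c')-2\mathcal E(c)=\sum_{\text{new }j}\int_{\partial D_j}\big(\rho'\tilde u-\Phi'\cdot\partial_\nu\Phi\big)+O^*(\varepsilon^5).$$
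On a new circle, $\tilde u=u(p_j)+O^*(\varepsilon^3)$, and $\Phi'$ is a constant plus $2r_j\iota_j\mathbf e+O^*(\varepsilon^3)$. There $\partial_\nu\Phi=\iota_j\mathbf e+O^*(\varepsilon)$, with integral $O^*(\varepsilon^6)$. So the integral above is $2\pi\varepsilon^2q_j'u(p_j)-4\pi r_j^2+O^*(\varepsilon^5)$, as required.

(4) Take the conformal field $\mathsf Z=e-(e\cdot X)X$ in the first line of (2.5). The term containing $\mathsf q$ vanishes. The function $\dot\chi+d\chi(\mathsf Z)$ is bounded and supported on a set of area $O^*(\varepsilon^2)$. Hence
$$0=\dot{\mathcal E}=\tfrac{8\pi}3\lambda\cdot e+o(|\lambda||e|),$$
so $\lambda=0$. Thus $\Phi$ is free boundary harmonic. It is conformal by (2.5) and an embedding by (2.4). Equivariance follows from uniqueness. ∎

## 3 Quantitative estimates for the torsion function

From now on we rescale to the sphere $S$ of radius $1/\varepsilon$, with chordal distance $|z-z'|$. The discs now have radius $\varepsilon a_j$, and $U=u/\varepsilon^2\lesssim 1$ satisfies
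$$\Delta U=2\pi\sum\mu_j-2,$$
where $\mu_j\ge0$ is supported in $\overline D_j$ and has mass $q_j+O^*(\varepsilon^2)$. For $\delta/4\le s\le\delta/2$,
$$\text{the mean of $U$ on }\partial B_s(p_j)\text{ is }q_j(L+O(1))+O(1).\tag{3.1}$$

A point is *free* if its distance from every centre is at least $\delta/2$. Let $\mathcal G(z,z')=-\log|z-z'|+\Gamma(z,z')$ be the Dirichlet Green function of $\Omega$, extended by zero.

**Lemma 3.1.** *For free points $z,z',z''$,*
$$\mathcal G(z,z')\le\log_+\frac1{|z-z'|}+C\log L,\qquad|\Gamma(z,z)|\le C\log L,$$
$$|\Gamma(z,z')-\Gamma(z'',z')|\le o(1)|z-z''|.$$
*On any disc of fixed radius, $\Gamma(\cdot,z')$ differs from a constant by $o(1)$ in $L^1$.*

*Proof.* Up to a constant, $\Gamma(z,z')=\int\log|z-y|\,d\omega(y)$, where $\omega$ is harmonic measure seen from $z'$. Hence $\Delta\Gamma(\cdot,z')\ge-\varepsilon^2/2$. Also $\int\mathcal G(\cdot,z')=\pi U(z')\lesssim1$. Averaging over discs of radius $L^C$ bounds $\Gamma$ from above within that distance of $z'$, and the maximum principle bounds $\mathcal G$ further away. Domain monotonicity gives $\Gamma(z,z)\ge\log(\delta/4)$.

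The mean of $\mathcal G(\cdot,z')$ on $\partial B_{\delta/4}(p_j)$ is $\omega(\partial D_j)(L+O(1))$. So $\omega(\partial D_j)=o(1)$, uniformly in $j$. The centres are $\delta$-separated, so $\omega$ gives mass $o(1)$ to every disc of fixed radius. In particular, $\int|z-y|^{-1}d\omega(y)=o(1)$ for free $z$. The last two claims follow from the integral formula. ∎

**Lemma 3.2.** *In the setting of Proposition 2.4(3), with sums over the new discs and errors $O^*(\varepsilon)$,*
$$U'=U-\sum q_j'\,\mathcal G(\cdot,p_j)\quad\text{on }\Omega',$$
$$U(p_j)=q_j'\big(L-\log a_j+\Gamma(p_j,p_j)\big)+\sum_{l\ne j}q_l'\,\mathcal G(p_j,p_l).$$
*If $c$ is $G$-invariant and the new discs form a free orbit $Gp$ with radius parameter $a$, then*
$$f(c')-f(c)=|G|\Big(a^2-\frac{U(p)^2}{2\Lambda(p)}\Big)+o(1),\qquad q'=\frac{U(p)}{\Lambda(p)}+o(1),\tag{3.2}$$
*where*
$$\Lambda(p)=L-\log a+\Gamma(p,p)+\sum_{g\ne1}\mathcal G(p,gp)=L+O(\log L).$$

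*Proof.* The linear system has matrix $L\cdot\mathrm{Id}+O(\log L)$. Solve it exactly and insert the solution in the first formula. The difference of the two sides is harmonic and $O^*(\varepsilon)$ on $\partial\Omega'$, hence everywhere. Comparing fluxes shows that the solution is $q'+O^*(\varepsilon)$. Proposition 2.4(3) then gives (3.2). ∎

The next lemma provides good positions for a new orbit.

**Lemma 3.3.** *Let $\psi$ be smooth with $|\Delta\psi|\le C_0$ and $|\nabla\psi|=O(1)$. Suppose that $U+\psi$ attains its maximum at $z^*$ and $U(z^*)\ge L/2$. Then there is a point $z$ with*
$$(U+\psi)(z)\ge\max(U+\psi)-C$$
*whose distance from all centres, and from $gz$ for $1\neq g\in G$, is at least $d_1$. The constants $C,d_1>0$ depend only on $C_0$ and $G$.*

*Proof.* The function $F=\max(U+\psi)-U-\psi$ is nonnegative and vanishes at $z^*$. By Jensen's formula, its mean over $B_2(z^*)$ is at most $C$, and
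$$\sum_j\int\log_+\frac1{|y-z^*|}\,d\mu_j(y)\le C.$$
The first bound and (3.1) give $q_j\ge1/3$ for all $p_j\in B_1(z^*)$. The second then shows that a disc of definite radius about $z^*$ contains no centre. On the disc of half this radius, $F\le C$ by Harnack's inequality. That disc contains a point at a definite distance from all its images. ∎

## 4 Rings of point vortices

For distinct points $y_1,\dots,y_N\in\mathbb C$ and a harmonic function $h$, put
$$W(y)=-\sum_{j<l}\log|y_j-y_l|+\tfrac12\sum_j|y_j|^2,\qquad W_h(y)=W(y)-\sum_jh(y_j).$$
In this section, $o(1)$ refers to the number of points tending to infinity.

**Double rings.** Let $t\in(0,\frac12)$ be rational, $s=1-2t$ and $R_t=\sqrt{2-2t}$. Let $n_1=2tm$ and $n_2=2sm$ be integers, so that $n_1+n_2=R_t^2m$. With $R_1=\sqrt t$ and $R_2=1$, consider the points $y=\sqrt m\,Z$, where
$$Z=R_\alpha e^{i\vartheta}(1+\xi_\alpha(\vartheta)),\qquad\vartheta\in\theta_\alpha+\tfrac{2\pi}{n_\alpha}\mathbb Z,\qquad\alpha=1,2 .$$
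The *phases* $\theta=(\theta_1,\theta_2)$ are parameters. Expand $\xi_\alpha$ in the functions $e^{ik\vartheta}$ with $-n_\alpha/2<k\le n_\alpha/2$, and put
$$\|\xi\|_r=\sum_{\alpha,k}(1+|k|)^r|\hat\xi_\alpha(k)|.$$
We always impose the linear conditions $\operatorname{Im}\hat\xi_\alpha(0)=0$ and $\sum Z=0$. Define
$$\mathsf D_k=(k-2)(ks-2)-4t^k,\qquad\beta_k=\frac{2(k-2)+2t^k(2+ks)}{\mathsf D_k}.$$
Then $\mathsf D_1=s$, $\mathsf D_2=-4t^2$ and $\beta_1=\beta_2=-R_t^2$. For $k\ge3$, $\mathsf D_k$ is strictly decreasing in $t$, positive at $s=2/(k-1)$ and negative at $s=2/k$. So it has exactly one zero $t_k$, and the numbers $t_k$ are distinct.

**Lemma 4.1.** *Let $t\notin\{t_3,t_4,\dots\}$ and $R>1$. Let $H$ be harmonic and small in $C^1$ on $\sqrt t/2<|Z|<R$, and put $h=mH(\cdot/\sqrt m)$. For large $m$, the function $\xi\mapsto W_h$ has a unique critical point $\xi(H,\theta)$ in a fixed small ball of $\|\cdot\|_1$. It is nondegenerate and smooth in $(H,\theta)$, and its derivatives in $H$ are bounded uniformly in $m$ and $\theta$. Up to $O(m^{-2})$, $\xi(0,\theta)$ is a pair of constants of size $O(1/m)$.*

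*Write the critical value as $m^2\mathcal W(H)$. Then $D\mathcal W[\dot H]=-\frac1m\sum\dot H(Z)$. On functions $H=\operatorname{Re}\sum H_kZ^k$ harmonic in $|Z|<R$, the form $D^2\mathcal W(0)$ converges in norm to*
$$B_t(H,\dot H)=\sum_{k\ge2}k\beta_k\operatorname{Re}\big(H_k\overline{\dot H_k}\big).$$

*Proof.* We have $dW_h=m\operatorname{Re}\sum\Xi_\alpha\,d\xi_\alpha$, where
$$\Xi_\alpha=R_\alpha e^{i\vartheta}\Big(\bar Z-\frac1m\sum_{Z'\ne Z}\frac1{Z-Z'}-2\partial_ZH(Z)\Big).$$
We must solve $\Xi=0$ modulo Lagrange multipliers. These are an imaginary constant on each ring and a constant added to $\partial_ZH$.

*Uniform analyticity.* Put $n=n_\alpha$ and $\omega=e^{2\pi i/n}$. The interaction within a ring contributes
$$-\frac1m\sum_{l=1}^{n-1}\frac1{(1-\omega^l)(1+T_l\xi)},\qquad T_l\xi=\sum_k\hat\xi(k)e^{ik\vartheta}\,\frac{1-\omega^{l(k+1)}}{1-\omega^l}.$$
Each quotient in $T_l\xi$ is a sum of $|k+1|$ terms $\pm\omega^{lr}$. Moreover,
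$$\sum_{l=1}^{n-1}\frac{\omega^{lr}}{1-\omega^l}=r-\frac{n+1}2\qquad(1\le r\le n).\tag{4.1}$$
So the term of degree $p$ in $\xi$ is a multilinear map from $\|\cdot\|_1$ to $\|\cdot\|_0$ of norm at most $n/2m$. The other terms of $\Xi$ are geometrically convergent Laurent series in the Banach algebra $\|\cdot\|_0$. Hence $\Xi$ is analytic in $(\xi,H)$, with bounds independent of $m$.

*Linearisation.* By (4.1), the linear part of the interaction within a ring has the Fourier multiplier
$$\frac{n-1-|k|(n-|k|)}{2m}.$$
For large $|k|$, its modulus is comparable to $|k|$. The coupling between the rings decays exponentially in $|k|$. Up to errors exponentially small in $m$, only the modes $\pm k$ interact. It therefore suffices to treat each fixed $k$ in the limit $m\to\infty$.

For $k=0$, the operator is $\xi_\alpha\mapsto2R_\alpha^2\operatorname{Re}\xi_\alpha$. For $k\ge1$, put $\mathsf a=\hat\xi_1(k)$, $\mathsf b=\overline{\hat\xi_1(-k)}$, $\mathsf c=\hat\xi_2(k)$ and $\mathsf d=\overline{\hat\xi_2(-k)}$. The linearised equations are
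$$\begin{aligned}\mathsf b+(1-k)\mathsf a&=kt^{k/2-1}(2s\mathsf c+H_k),&\mathsf a+(1-k)\mathsf b&=0,\\ \mathsf d+(1-ks)\mathsf c&=kH_k,&\mathsf c+(1-ks)\mathsf d&=2kt^{k/2+1}\mathsf b.\end{aligned}$$
Eliminate $\mathsf a$ and $\mathsf c$, and put $\mathsf b'=2t^{k/2+1}\mathsf b$. This gives
$$\big(2-k-2t^k(1+ks)\big)\mathsf b'-2ks^2t^k\mathsf d=0,\qquad(1-ks)\mathsf b'+s(2-ks)\mathsf d=H_k .$$
The determinant is $s\mathsf D_k\ne0$, and $\mathsf b'+2s\mathsf d=-\beta_kH_k$. The first variation of $\frac1m\sum Z^k$ is therefore
$$k\,\overline{(\mathsf b'+2s\mathsf d)}=-k\beta_k\overline{H_k}.$$
Since $\beta_1\ne0$, the condition $\sum Z=0$ determines its multiplier, which cancels $H_1$.

The linearisation thus has a uniformly bounded inverse. For $H=0$, regular polygons with squared radii $R_\alpha^2-1/2m$ solve the equation up to exponentially small errors. The implicit function theorem now gives $\xi(H,\theta)$, and the variation of the moments gives $B_t$. ∎

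Let $K\subset\mathrm O(2)$ be generated by a rotation of finite order and possibly by complex conjugation. We take $n_1,n_2$ divisible by $|K|$. If $K$ is dihedral, we fix $\theta_\alpha=\pi/n_\alpha$. By uniqueness, a $K$-invariant $H$ then gives $K$-invariant rings on which $K$ acts freely. Nondegeneracy passes to the invariant variations.

**Definition 4.2.** A *$K$-core* is a smooth family $\zeta(\theta,w)$, with $\theta$ in a torus (possibly a point) and $w$ in a ball about $0$. It must give local coordinates on the manifold of $K$-invariant configurations with free action and centroid zero, and satisfy:

- (a) For each $\theta$, the point $w=0$ is a nondegenerate critical point of $w\mapsto W(\zeta(\theta,w))$.
- (b) There are at least three *marked* points, not all collinear, and a number $\gamma>0$ with the following property. Every permutation of the points of $\zeta(\theta,w)$ which changes all distances by less than $\gamma$ acts on the marked points like an element of $K$.

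**Proposition 4.3.** *A $K$-core exists.*

*Proof.* Let $k=100|K|$, $\omega=e^{2\pi i/k}$ and $\mathcal S=K\{\omega,\omega^2,\omega^4\}$. This is a set of $k$-th roots of unity on which $K$ acts freely. Its group of isometries is exactly $K$.

Take a double ring with scale $m=n$ and $t$ near $t_k$. Add marked points $\sqrt n\,Z_\sigma$ outside the rings, where
$$Z_\sigma=R_t\,\sigma\exp(i\theta_3+\varrho_\sigma+i\alpha_\sigma),\qquad\sigma\in\mathcal S,\qquad\sum\alpha_\sigma=0 .$$
If $K$ is dihedral, set $\theta_3=0$. Translating the centroid of all $N$ points to zero changes $W$ by $-\frac n{2N}|\sum Z_\sigma|^2$.

Eliminate $\xi$ by Lemma 4.1, with $H=\frac1n\sum_\sigma\log|Z-Z_\sigma|$, and expand $\mathcal W$ to second order. Up to a function of the phases and an error $o(1)$ in $C^2$, the resulting energy is
$$n\sum_\sigma\Big(\tfrac12|Z_\sigma|^2-R_t^2\log|Z_\sigma|\Big)+V_t,$$
where
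$$V_t=-\frac12\sum_{\sigma\ne\sigma'}\log|Z_\sigma-Z_{\sigma'}|-\frac{|\sum Z_\sigma|^2}{2R_t^2}+\sum_{l\ge2}\frac{\beta_l}{2l}\Big|\sum_\sigma Z_\sigma^{-l}\Big|^2 .$$
The first sum has a nondegenerate minimum in $\varrho$ at $\varrho=0$.

As $t\to t_k$, we have $|\beta_k|\to\infty$, while the other $\beta_l$ stay uniformly bounded. So at $\varrho=0$ the function $V_t/\beta_k$ converges in $C^2$ to a positive multiple of $|\sum e^{ik\alpha_\sigma}|^2$. This limit has a nondegenerate maximum at $\alpha=0$. Fix a rational $t\ne t_k$ close to $t_k$, and then let $n$ be large. For all phases we obtain a nondegenerate critical point with $(\varrho,\alpha)$ as small as we wish. This proves (a).

The marked points are exactly the points without close neighbours. Their mutual distances, divided by $R_t\sqrt n$, are as close as we wish to those of $\mathcal S$. So a permutation as in (b) induces an isometry of $\mathcal S$. ∎

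**The cage.** Fix a $K$-core, and let $t=1/10$ from now on. Then $R_t^2=1.8$ and $\beta_k>0$ for all $k\ge3$. Hence
$$B_t(H,H)\ge-3.6\,|H_2|^2.\tag{4.2}$$
Let $\mathscr H$ be the Hilbert space of $K$-invariant functions $H=\operatorname{Re}\sum_{k\ge1}H_kZ^k$ with norm $\|H\|^2=\sum k|H_k|^2\,1.1^{2k}$.

A *cluster* consists of a double ring of scale $m$, called the *cage*, and the points $\sqrt m\,A+\zeta_j(\theta,w)$ of a translated core. Here $A\in\mathbb C$ is fixed by $K$. The phases of cage and core range over a torus $\mathbb T$.

**Proposition 4.4.** *Let $\epsilon_0>0$ be small and $m$ large. For $\|H\|\le\epsilon_0$ and $\theta\in\mathbb T$, there is a cluster $Y(H,\theta)$ which is a nondegenerate critical point of $W_h$ in the variables $(\xi,A,w)$. It is smooth in $(H,\theta)$. The cage lies within $\sqrt m/100$ of its two circles, and the core within $\sqrt m/100$ of the origin.*

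*Fix $y^0=Y(0,\theta^0)$ and put $\mathcal N(H,\theta)=m^{-2}\big(W_h(Y(H,\theta))-W_h(y^0)\big)$. Its derivatives in $H$ satisfy, uniformly in $m$ and $\theta$,*
$$\|D^2\mathcal N\|\le C,\qquad\|D\mathcal N(H)-B_t(H,\cdot)\|\le C\|H\|^2+o(1).\tag{4.3}$$

*Proof.* Let $Z_j=A+\zeta_j/\sqrt m$, for $1\le j\le N$, be the rescaled core points. Eliminate $\xi$ by Lemma 4.1, with potential $H+\frac1m\sum\log|Z-Z_j|$. Put
$$H^{\rm in}=H+\frac1m\sum_{\rm cage}\log|\cdot-Z|.$$
On $|Z|<1/10$, the gradient and higher derivatives of $H^{\rm in}$ are $O(\|H\|+1/m)$. Their derivatives in $(A,w)$ are $O(1/m)$, and their derivatives in $H$ are bounded. Since $\sum\zeta_j=0$, the remaining equations are
$$A=\frac1N\sum_j\nabla H^{\rm in}(Z_j),\qquad\partial_wW(\zeta)=\sum_j\sqrt m\,\big(\nabla H^{\rm in}(Z_j)-\nabla H^{\rm in}(A)\big)\cdot\partial_w\zeta_j.$$
Both right sides are $O(\|H\|+1/m)$ in $C^1$ as functions of $(A,w)$. By Definition 4.2(a), there is a nondegenerate solution with uniformly bounded derivative in $H$.

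Finally, $D\mathcal N[\dot H]=-\frac1m\sum(\dot H(Z)-\dot H(Z^0))$, summed over the rescaled points of $Y(H,\theta)$ and $y^0$. The core contributes $O(1/m)$, and Lemma 4.1 gives (4.3). ∎

## 5 Existence of a critical configuration

Constants called $C$ or $d_0$ are independent of $m$, $\delta$ and $b$. Unless stated otherwise, $O(\cdot)$ and $o(\cdot)$ refer to $b\to\infty$ with $m$ and $\delta$ fixed. Appendix A records the order of the choices.

### 5.1 A modified minimisation problem

**Sites.** If $G$ contains a nontrivial rotation, choose $o\in S$ on its axis. Otherwise $G$ is trivial, or $\{\pm\mathrm{Id}\}$, or generated by a reflection. In the last case choose $o$ on the mirror, and in the other two cases anywhere.

Let $K$ be the stabiliser of $o$. Let $z$ be the stereographic coordinate at $o$ in which $K$ acts as in Section 4, and put $Z=z/\sqrt m$. We place a cluster $y$ at $o$, and its images at the other *sites* $go$.

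The remaining centres are called *bulk* centres, and they form free orbits. The total number of centres is $b$. This is possible for every large multiple $b$ of $|G|$. Let $x$ denote the bulk centres together with all $b$ radii, and write $(x,y)$ for the resulting $G$-invariant configuration.

Fix a maximal family $\mathcal D$ of disjoint closed discs of radius $L$ which $G$ permutes freely. Let $\mathcal X$ be the set of all $x$ such that $(x,y^0)$ is admissible and each member of $\mathcal D$ contains a bulk centre. For small $\delta$, this set is compact and nonempty. Its configurations stay admissible when boundedly many discs are deleted.

**The field on the cage.** Fix a radial bump function $\varsigma$ with integral one, supported in $1.2<|Z|<1.25$. For a function $v$, define $\mathcal Hv\in\mathscr H$ by averaging $v$ over $K$ and taking the coefficients $2\int\varsigma Z^{-k}v$. The operator $\mathcal H$ is bounded on $L^1$. It annihilates radial functions and reproduces invariant functions harmonic in $|Z|<1.25$ up to a constant. With $U$ the torsion function of $(x,y^0)$, put
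$$H(x)=\mathcal H\Big[m^{-1}\Big(U-\sum_j\log|z-y_j^0|\Big)\Big].$$

**The functional.** Let $\mathsf t$ be smooth, concave and nondecreasing, with $\mathsf t\le\epsilon_0$ and $\mathsf t(r)=r$ for $r\le\epsilon_0/2$. Put $\tilde{\mathcal N}(H,\theta)=\mathcal N(\mathsf t(\|H\|)H/\|H\|,\theta)$. By (4.2) and (4.3), with $o(1)$ referring to $m\to\infty$,
$$\|D\tilde{\mathcal N}\|\le C\epsilon_0+o(1),\qquad D\tilde{\mathcal N}(H)[H]\ge-3.6|H_2|^2-C\epsilon_0\|H\|^2-o(1)\|H\|.\tag{5.1}$$
Here $C$ is independent of $\epsilon_0$. Also $D^2\tilde{\mathcal N}$ is bounded uniformly in $m$.

Let $U^0$ be the logarithmic potential of the two limiting rings minus a neutralising disc:
$$U^0(Z)=2t\log\max(|Z|,\sqrt t)+2s\log\max(|Z|,1)-\frac1\pi\int_{|Z'|<R_t}\log|Z-Z'|\,dZ'.$$
It vanishes for $|Z|\ge R_t$ and is negative for $1\le|Z|<R_t$. Note that $R_t>1.3$. Fix a smooth radial function $\Pi\ge0$, supported in $|Z|<1$, with $\Pi>U^0$ on $|Z|\le1$. Let $P$ be the $G$-invariant function on $S$ which equals $m\Pi(Z)$ near $o$ and vanishes away from the sites. On $\mathcal X\times\mathbb T$, define
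$$J(x,\theta)=f(x,y^0)+|Go|\,m^2\tilde{\mathcal N}(H(x),\theta)+\sum_{\text{bulk }p}P(p).$$
The second term accounts for the response of the clusters to the field. The third keeps bulk centres out of the cages. The function $J$ is continuous, and we put
$$\mathcal X_1=\{J\le\min J+1\}.$$

### 5.2 Almost minimisers

Let $(x,\theta)\in\mathcal X_1$, and consider the configuration $(x,y^0)$. We assume that $\delta$ is smaller than the constants $d_1$ supplied below by Lemma 3.3.

**Lemma 5.1.** *All charges are $1+o(1)$, and $e^{-4}\le a_j\le2$. Each member of $\mathcal D$ has at least two bulk centres in its interior. The torsion function is at most $(1+o(1))L$, and equals $(1+o(1))L$ at free points. The last statement also holds after deleting boundedly many discs.*

*Proof.* The charges sum to $b-o(b)$, so $\max U\ge(1-o(1))L$ by (3.1). Call a bulk orbit *removable* if every member of $\mathcal D$ still contains a bulk centre after its deletion. All but $O(b/L^2)$ orbits are removable. So some removable orbit has charge at most $1+o(1)$.

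Delete any removable orbit $Gp$, of charge $q$, and let $U^-\ge U$ be the new torsion function. Reinsert the orbit at the point given by Lemma 3.3 with $\psi=0$. The last two terms of $J$ change by $O(1)$. Hence (3.2) gives
$$(\max U^-)^2\le(1+o(1))\,q^2L^2+O(L).\tag{5.2}$$
Choosing $q\le1+o(1)$, we get $\max U\le(1+o(1))L$. So all charges are at most $1+o(1)$.

An empty disc of radius $L/10$ would force $\max U\ge L^2/300$. So there is none, which proves the claim about $\mathcal D$. Every bulk orbit is therefore removable, and (5.2) shows that every bulk charge is $1+o(1)$. Harnack's inequality, applied to $\max U-U$, gives $U=(1+o(1))L$ on $\partial B_{\delta/2}(p)$ for each bulk centre $p$.

By Lemmata 3.1 and 3.2, deleting boundedly many discs raises $U$ by $O(\log L)$ at free points. Delete the clusters and apply the minimum principle. This shows that $U\ge(1-o(1))L$ at all free points. So the cluster charges are $1+o(1)$ as well. The statement after deletions follows from the maximum and minimum principles.

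Finally, change the radius parameter of one orbit from $a$ to $1/2$. This changes $H(x)$ by $o(1)$. By (3.2), it changes $f$ by $|G|$ times the change in $a^2-\frac12\log a$, up to $o(1)$. Thus $a^2-\frac12\log a<2$, which gives the bounds on $a$. ∎

The linear functional $v\mapsto m^2D\tilde{\mathcal N}(H(x),\theta)[\mathcal H(v/m)]$ is integration against a smooth function $\sigma$ supported in $1.2<|Z|<1.25$. We have $\int\sigma=0$, and $|\sigma|\le C\epsilon_0$ for large $m$. Extend $\sigma$ to the other sites by $G$, and put
$$\phi=-\int_S\sigma(z')\log|\cdot-z'|\,dz',\qquad\psi=\phi-P,\qquad\Theta=U+\psi .$$
Then $|\Delta\psi|\le C$ and $|\psi|\le Cm$.

**Lemma 5.2.** *There is $d_0>0$ such that each bulk centre $p$ has distance at least $d_0$ from all other centres. If $\Theta_p$ is the mean of $\Theta$ on $\partial B_{d_0/2}(p)$, then*
$$\Theta(z)\le\Theta_p+C+\tfrac12|z-p|\ \text{ on }S,\qquad\Theta\ge\Theta_p-C\ \text{ on }\partial B_{d_0/2}(p).$$

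*Proof.* Delete $Gp$. Let $U^-,\mathcal G,\Gamma,\Lambda$ refer to the resulting configuration, and put $\Theta^-=U^-+\psi$. Reinsert the orbit at a point $z$ whose distance from all centres and from its own images is at least $d_1$.

By Lemmata 3.1, 3.2 and 5.1, $mH(x)$ changes by
$$\mathcal H\sum_g\big(\log|\cdot-gz|-\log|\cdot-gp|\big)+o(1).$$
This has norm at most $C$, because $\mathcal H$ annihilates constants. Since $D^2\tilde{\mathcal N}$ is bounded, the last two terms of $J$ change by $-|G|(\psi(z)-\psi(p))$, up to an error at most $C$. So (3.2) gives
$$\frac{U^-(z)^2}{2\Lambda(z)}+\psi(z)\le\frac{U^-(p)^2}{2\Lambda(p)}+\psi(p)+C.$$
At both points, $U^-$ and $\Lambda$ are $(1+o(1))L$. Therefore
$$\Theta^-(z)\le\Theta^-(p)+C+\big(\tfrac12+o(1)\big)\big(\Lambda(z)-\Lambda(p)\big).$$
Put $I_p=\sum_{g\ne1}\log_+(1/|p-gp|)$. By Lemma 3.1 and the inequality $|p-gp|\le|z-gz|+2|z-p|$,
$$\Lambda(z)-\Lambda(p)=\sum_{g\ne1}\log\frac{|p-gp|}{|z-gz|}+o(1)|z-p|\le C+\tfrac18|z-p|-I_p .$$
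Now apply Lemma 3.3 to $\Theta^--\frac14\sqrt{1+|\cdot-p|^2}$. It extends the resulting bound to every $z\in S$, in the form
$$\Theta^-(z)\le\Theta^-(p)+C+\tfrac14|z-p|-\tfrac13I_p.\tag{5.3}$$
Average over $\partial B_1(p)$ and use Jensen's formula. This bounds $I_p$ by $C$, and likewise $\sum\log_+(1/|p-p_j|)$ over the remaining centres. The separation follows.

By Lemma 3.2, $\Theta=\Theta^--q\sum_g\mathcal G(\cdot,gp)+o(1)$ on the original domain. By Lemma 3.1, at a free point $z$ the function $\mathcal G(\cdot,gp)$ is at least its mean on $\partial B_{d_0/2}(p)$ minus
$$C+C\log(1+|z-p|)+o(1)|z-p|.$$
The mean of $\Theta^-$ on that circle is within $C$ of $\Theta^-(p)$. So (5.3) gives the upper bound at free points. It extends to all points because $\Delta\Theta\ge-C$. The lower bound follows from the upper bound and Harnack's inequality. ∎

The next lemma shows that the two modifications in $J$ are inactive.

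**Lemma 5.3.** *Let $\epsilon_0$ be small, then $m$ large, then $b$ large. On $\mathcal X_1$ we have $\|H(x)\|<\epsilon_0/2$, and no bulk centre lies in $|Z|\le1.3$.*

*Proof.* Suppose not. Take counterexamples with $m\to\infty$, and with $b$ so large that all errors which vanish as $b\to\infty$ are negligible.

*A priori bounds.* At each site, let $\mu$ be the sum of the measures $\mu_j$ of the cluster. Let $B$ be the disc about the site with area $\pi\mu(S)$. Let $U^{\rm c}$ be the sum over all sites of the potentials $\int\log|\cdot-z'|\,(d\mu-\pi^{-1}1_B\,dz')$.

Then $U^{\rm c}\le Cm$. Near $o$, $U^{\rm c}/m$ converges to $U^0(Z)$ in $L^1_{\rm loc}$, and locally uniformly on $|Z|\ge1.1$. Since $\Delta U^{\rm c}\ge-2$ and $U^0$ is continuous, also $\limsup U^{\rm c}/m\le U^0$ locally uniformly.

With $r$ the geodesic distance to the union of the discs $B$, put
$$\varpi=\tfrac12\big(\sqrt{1+r^2}-1\big),\qquad\ell=\min_{\text{bulk }p}\big(\Theta_p+\varpi(p)\big),\qquad v=U-U^{\rm c}-\ell .$$
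Then $\Delta v=2\pi\sum_{\rm bulk}\mu_j-2\cdot1_{S\setminus\bigcup B}$. In the orbit of a centre attaining $\ell$, choose the point nearest to $o$. Lemma 5.2 gives
$$\Theta-\ell\le C\sqrt m+\tfrac12|z-o|\ \text{ on }S,\qquad\Theta-\ell\ge-\varpi-C\ \text{ on each }\partial B_{d_0/2}(p).\tag{5.4}$$
Off the bulk discs, $v+\varpi$ is superharmonic. So $v+\varpi\ge-Cm$ outside the discs $B_{d_0/2}(p)$. The first bound in (5.4) controls $v$ from above for $|Z|\ge1.1$, and $v$ is subharmonic in $B$.

*The limit.* The bulk centres are $d_0$-separated. So mollifying $v$ at unit scale gives a function with bounded Laplacian, which differs from $v$ by at most $C$ outside the discs $B_{d_0/2}(p)$. After dividing by $m$ and passing to a subsequence, these functions converge locally uniformly in $Z$. The limit, again called $v$, is bounded on $\mathbb C$ and satisfies
$$\Delta v=2\pi\mu_\infty-2\cdot1_{|Z|>R_t}.$$
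Here $\mu_\infty\ge0$ has bounded density and is supported in the set $\mathcal Z$ of limit points of bulk centres. We may assume that $\sigma$ and $\phi/m$ also converge, to limits $\sigma$ and $\phi$. They satisfy $\Delta\phi=-2\pi\sigma$ and $|\phi|\le C\epsilon_0$. Moreover, $H(x)\to H:=\mathcal Hv$.

Put $\mathcal O=\Pi-U^0$. This function is positive for $|Z|<R_t$ and zero elsewhere. By (5.4),
$$v+\phi\le\mathcal O\ \text{ on }\mathbb C,\qquad v+\phi=\mathcal O\ \text{ on }\mathcal Z.\tag{5.5}$$
Thus $v\le C\epsilon_0$ for $|Z|\ge R_t$. By subharmonicity, this holds everywhere. So $\mathcal O\le C\epsilon_0$ on $\mathcal Z$. For small $\epsilon_0$, the set $\mathcal Z$ therefore misses $|Z|\le1.3$. In particular, $v$ is harmonic in this disc and equals $H+v(0)$ there.

*Uniqueness of the limit.* By (5.5), $(v+\phi)\Delta v\ge0$. Integrate against logarithmic cutoffs, using that $v+\phi$ is bounded and $\nabla\phi\in L^2$. With (5.1), this gives
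$$\frac1{2\pi}\int|\nabla v|^2\le-\frac1{2\pi}\int\nabla\phi\cdot\nabla v=-\int\sigma v\le3.6\,|H_2|^2+C\epsilon_0\|H\|^2 .$$
The Dirichlet integral of $v$ over $|Z|<1.3$ is $\pi\sum k|H_k|^2\,1.3^{2k}$. The integral over the exterior is at least as large. Hence
$$\sum_kk|H_k|^2\,1.3^{2k}\le3.6\,|H_2|^2+C\epsilon_0\|H\|^2.$$
Since $2\cdot1.3^4>5.7$, this forces $H=0$ for small $\epsilon_0$. So both conclusions hold along the subsequence, a contradiction. ∎

### 5.3 The critical point

Fix $m$ as in Lemma 5.3. Choose $\delta$ smaller than half of $e^{-4}$, of $d_0$, of $d_1$, and of all distances within the clusters $Y(H,\theta)$. By Lemmata 5.1 and 5.2, $\mathcal X_1$ lies in the interior of $\mathcal X\times\mathbb T$.

**Proposition 5.4.** *For large $b$, the function $f$ has a critical point $(x,y)$, where $(x,\theta)\in\mathcal X_1$ for some $\theta$ and $y$ is as close as we wish to $Y(H(x),\theta)$.*

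*Proof.* Let $(x,\theta)\in\mathcal X_1$ and $h=mH(x)(\cdot/\sqrt m)$. Let $U^{\rm b}$ be the torsion function of the bulk discs alone. Let $y$ be any cluster near the family $Y$. By Lemmata 3.1, 3.2, 5.1 and 5.3, its charges in $(x,y)$ are $1+o(1)$. On $|Z|\le1.25$, outside the discs, the torsion function of $(x,y)$ is
$$U^{\rm b}+\sum_j\log|z-y_j|+\text{const}+o(1).$$
The choice $y=y^0$ shows that $U^{\rm b}=h-\frac12|z|^2+\text{const}+o(1)$ on $|Z|\le1.1$. Taking first Fourier modes about $y_j$ gives $\kappa_j=-\nabla_jW_h(y)+o(1)$. By Proposition 2.4(2),
$$\nabla_yf(x,y)=|Go|\,\nabla W_h(y)+o(1).\tag{5.6}$$

Let $\eta$ denote a displacement of the variables $(\xi,A,w)$, and put
$$F(x,\theta,\eta)=f\big(x,Y(H(x),\theta)+\eta\big).$$
No disc meets the support of $\varsigma$, so $H$ is smooth near $\mathcal X_1$ and $F$ is $C^1$. Integrate (5.6) along a path from $y^0$ to $Y(H(x),\theta)$ within the family $Y$. By Lemma 5.3, this gives $F(x,\theta,0)=J(x,\theta)+o(1)$. Also
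$$\partial_\eta F=\mathcal B\eta+O(|\eta|^2)+o(1).$$
Here $\mathcal B(x,\theta)$ is symmetric, and $\mathcal B^{\pm1}$ are bounded independently of $b$.

Let $P_\pm$ be the positive and negative spectral projections of $\mathcal B$. For a small fixed $\varrho>0$, put
$$\mathcal R=\{(x,\theta,\eta):(x,\theta)\in\mathcal X_1,\ |P_\pm\eta|\le\varrho\}.$$
For large $b$, we have $|F-J|\le\frac14$ on $\mathcal R$. Moreover, $\pm\,\partial_\eta F\cdot P_\pm\eta>0$ on the face $|P_\pm\eta|=\varrho$.

Suppose that $F$ has no critical point in $\mathcal R$. Consider the vector field $(-\beta\,\partial_{(x,\theta)}F,-\partial_\eta F)$ with $\beta>0$ small, and replace it by a close smooth approximation. Along its flow, $F$ decreases at a definite rate. The flow enters $\mathcal R$ transversally through the face $|P_+\eta|=\varrho$ and leaves transversally through $|P_-\eta|=\varrho$.

Start the flow on the disc $\{P_+\eta=0,\ |\eta|\le\varrho\}$ over a minimiser of $J$. Along these trajectories $J\le\min J+\frac12$, so they never reach the boundary of $\mathcal X_1$. Each must therefore leave through $|P_-\eta|=\varrho$, at a time depending continuously on its starting point. Parallel transport the final vector $P_-\eta$ back along the trajectory, using a metric connection on the bundle $\operatorname{im}P_-$. This retracts the disc onto its boundary, which is impossible. Hence $F$ has a critical point.

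The variables $(x,\theta,\eta)$ are local coordinates on the $G$-invariant configurations whose cage at $o$ has centroid zero. If $K$ contains a nontrivial rotation, this condition is automatic. Otherwise the rotations commuting with $G$ move the centroid in every direction fixed by $K$, and they preserve $f$. In both cases, our point is critical among all $G$-invariant configurations. Since $f$ is $C^1$ and $G$-invariant, it is a critical point of $f$. ∎

## 6 The symmetry group

Let $\Phi$ be the embedding associated with $(x,y)$ by Proposition 2.4(4), and let $\Sigma=\Phi(\Omega)$. This surface is $G$-invariant. Its $j$-th boundary curve lies within $O^*(\varepsilon^2)$ of $p_j$ on the unit sphere. So on $S$, every symmetry of $\Sigma$ permutes the centres up to an error $o(1)$.

Neighbouring points of a cage are at distance $O(m^{-1/2})$. We take $m$ so large that this is less than $d_0/4$. By Lemmata 5.2 and 5.3, a bulk centre has no neighbour within $d_0/2$.

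**Proposition 6.1.** *The symmetry group of $\Sigma$ equals $G$.*

*Proof.* Let $R\in\mathrm O(3)$ preserve $\Sigma$. It maps cage points to cluster points, since these are the only centres with close neighbours. The sites are at mutual distance of order $1/\varepsilon$. After composing $R$ with an element of $G$, we may therefore assume that it maps the cage at $o$ into the cluster at $o$.

The outer ring is close to the circle $|Z|=1$, and the whole cluster lies in $|Z|\le1.02$. So $R$ moves $o$ by at most $0.05\sqrt m$. It follows that $R$ maps the core into $|Z|\le0.07$, where there are no other centres.

Thus $R$ permutes the core points and changes their distances by $o(1)$. By Definition 4.2(b), after composing with an element of $K$, it preserves each marked boundary curve. It then fixes the centroids of these curves in $\mathbb R^3$.

Take three marked points which are not collinear. On the unit sphere, their determinant is of exact order $\varepsilon^2$, and their mutual distances are $O(\varepsilon)$. Replacing them by the centroids changes the determinant by $O^*(\varepsilon^3)$. So $R$ fixes three linearly independent vectors, and $R=\mathrm{Id}$. ∎

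**Proof of Theorem 1.1.** By Propositions 2.4 and 5.4, $\Sigma$ is an embedded free boundary minimal surface diffeomorphic to a circle domain with $b$ boundary circles. This is claim 1. Claim 2 is Proposition 6.1.

The torsion function of $(x,y)$ is at most $U^{\rm b}\le(1+o(1))L$. So Lemma 2.6(b) gives
$$1-|\Phi|\le(1+o(1))\,\varepsilon^2L=(2+o(1))\,b^{-1}\log b,$$
which proves claim 3.

For the last assertion, keep the core fixed and let $N$ be its number of points. The constant $d_0$ does not depend on $m$. Suppose that two surfaces with cage scales $m$ and $m'$ are congruent. The congruence maps the cage points of each to cluster points of the other, so $1.8\,|m-m'|\le N$. We may choose any finite number of scales with larger mutual differences. For all sufficiently large multiples $b$ of $|G|$, they give pairwise non-congruent surfaces. ∎

## Appendix A. Order of the constants

Each choice depends only on those above it.

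| Choice | Requirement | Reference |
|---|---|---|
| $o$, $K$ | determined from $G$ | Section 5.1 |
| $k$, $t$, $n$ for the core | $k=100\lvert K\rvert$, $t$ near $t_k$, $n$ large | Proposition 4.3 |
| $t$ for the cage, $\Pi$ | $t=1/10$ | Sections 4 and 5.1 |
| $\epsilon_0$ | small | Proposition 4.4, Lemma 5.3 |
| $d_1$, $d_0$ | supplied by the estimates | Lemmata 3.3 and 5.2 |
| $m$ | large, divisible by $10\lvert K\rvert$ | Lemma 5.3, Section 6 |
| $\delta$, $\varrho$ | small | Section 5.3 |
| $b$ | large, divisible by $\lvert G\rvert$ | throughout |
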